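\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Finite-time blow-up]{Finite-time blow-up for cross-diffusion \\
population models with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The entropy structure of the Shigesada--Kawasaki--Teramoto population model does not prevent blow-up. For six or more species, a symmetric matrix of strictly positive self- and cross-diffusion coefficients is constructed such that, in every smooth bounded planar domain with no-flux boundary conditions, a smooth positive solution becomes unbounded in finite time. The linear diffusivities and the Lotka--Volterra terms are arbitrary. The singularity is asymptotically self-similar, and its profile is obtained by a degree argument. The construction uses the triangle inequalities satisfied by the pressures of three mutually repelling species, which are saturated one after the other.
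\end{abstract}

\maketitle

\section{Introduction}

This paper shows that populations which only repel each other can concentrate to infinite density in finite time, even if their dynamics is the gradient flow of the Boltzmann entropy. Random walks on a lattice lead formally to the population models
\begin{equation}\label{1.vf}
  \pa_t u_i=\diver\bigg(q(u_0)^2\na\frac{u_ip_i(u)}{q(u_0)}\bigg),\quad u_0=1-\sum_{i=1}^n u_i,
\end{equation}
whose weak solutions and large-time behavior were studied in \cite{CJLL23,ZaJu17}. With volume filling, $q(0)=0$, the entropy structure provides pointwise bounds \cite{Jue15}. The best-known member of the class, the model of Shigesada, Kawasaki, and Teramoto (SKT) \cite{SKT79}, has $q=1$ and affine $p_i$. Whether its smooth solutions stay bounded and exist for all times is a long-standing question; see, e.g., \cite{BMM21,DeMo24}. We give a negative answer for the multi-species model in two space dimensions, under the hypotheses of the entropy theory.

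The density $u_i(x,t)$ of the $i$th species solves
\begin{align}
  &\pa_t u_i=\Delta(u_ip_i(u))+b_i(u),\quad p_i(u)=a_{i0}+\sum_{j=1}^n a_{ij}u_j
  \quad\mbox{in }\Omega,\ t>0, \label{1.eq}\\
  &\na u_i\cdot\mathbf{n}=0\quad\mbox{on }\pa\Omega,\quad u_i(\cdot,0)=u_i^0\quad\mbox{in }\Omega,
  \quad i=1,\ldots,n, \label{1.bic}
\end{align}
where $\mathbf{n}$ is the outer unit normal. The coefficients $a_{ij}\ge0$ are in \emph{detailed balance} if $\pi_ia_{ij}=\pi_ja_{ji}$ for some $\pi_i>0$. For symmetric $(a_{ij})$ and $b_i=0$, positive solutions satisfy
\begin{equation}\label{1.ei}
  \frac{d}{dt}\int_\Omega\sum_{i=1}^n u_i\log u_i\,dx
  +\int_\Omega\bigg(4\sum_{i=1}^n a_{i0}|\na\sqrt{u_i}|^2
  +2\sum_{i,j=1}^n a_{ij}|\na\sqrt{u_iu_j}|^2\bigg)dx=0.
\end{equation}

Problem \eqref{1.eq}--\eqref{1.bic} has a unique local classical solution \cite{Ama90}. The entropy identity yields global weak solutions for two species \cite{ChJu04} and, under detailed balance, for any number of species \cite{CDJ18}; see \cite{CJW23} for other sufficient conditions. It also yields weak--strong uniqueness \cite{ChJu19} and, for two species, partial regularity of bounded solutions \cite{BRZ22}. Global smooth solutions have been found for triangular systems \cite{Ber26,BDD25,HNP15}, for two species with equal diffusion rates \cite{LoWi15}, in perturbative regimes \cite{DeMo24}, and in the plane if the diffusion matrix is positive definite \cite{Le16}.

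We impose the following conditions:
\begin{itemize}
\item[\bf (H1)] Domain: $\Omega\subset\R^2$ is bounded, $\pa\Omega$ is smooth, and $0\in\Omega$.
\item[\bf (H2)] Lower-order terms: $a_{i0}\ge0$ and $b_i(u)=u_i(b_{i0}-\sum_{j=1}^n b_{ij}u_j)$ with $b_{ij}\in\R$.
\end{itemize}

\begin{theorem}[Finite-time blow-up]\label{thm}
Let $n\ge6$ and let $k>0$ be sufficiently small. There exist a symmetric matrix $(a_{ij})_{i,j=1}^n$ with strictly positive entries and a smooth radial function $U:\R^2\to(0,\infty)^n$, for which $|y|^kU(y)$ has a limit in $(0,\infty)^n$ as $|y|\to\infty$, with the following property. If (H1)--(H2) hold, then there are $T,\delta,C>0$ and a positive solution $u\in C^\infty(\overline\Omega\times[0,T))$ to \eqref{1.eq}--\eqref{1.bic} such that
$$
  \bigg|u(x,t)-\frac{1}{\lambda^k}U\Big(\frac{x}{\lambda}\Big)\bigg|\le C(|x|+\lambda)^{\delta-k},
  \quad\lambda=\big((2+k)(T-t)\big)^{1/(2+k)}.
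$$
In particular, every $u_i(0,t)$ tends to infinity like $(T-t)^{-k/(2+k)}$ as $t\to T$.
\end{theorem}

Thus detailed balance, self-diffusion, linear diffusion, and logistic damping together do not imply boundedness. Higher dimensions and weak solutions are discussed in Remark \ref{rem.ext}.

We explain the proof. Let $V_i=U_i\sum_{j=1}^na_{ij}U_j$ be the \emph{pressure} of the $i$th species. The profile has to solve
\begin{equation}\label{1.prof}
  \Delta V_i=kU_i+y\cdot\na U_i\quad\mbox{in }\R^2.
\end{equation}
We integrate this system from infinity towards the origin in the variable $s=-\log|y|$. Where a species diffuses fast, $V_i$ is nearly harmonic, hence nearly affine in $s$. The profile is regular at the origin only if all slopes are eventually removed. This is difficult for symmetric coefficients: a species contributes at most its own pressure to the pressure of another one, so the species with the largest pressure cannot simply be steered by the others.

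We use two ideas. First, the pressures of three species that repel each other and have no self-diffusion satisfy the triangle inequalities. We arrange that their slopes are positive and strongly ordered. Then $V_1$ reaches $V_2+V_3$. At this point the first species expels the other two and becomes slow. Once its slope is removed, $V_2$ reaches $V_1+V_3$, and finally $V_3$ reaches $V_1+V_2$.

Second, the slope can be removed exactly at each of these three transitions with the help of one partner species. This rests on a two-species solution to \eqref{1.prof} that is regular at the origin and has one component vanishing on a circle (Lemma \ref{lem.core}). A degree argument in fifteen parameters joins the pieces. The profile is then placed into $\Omega$ by a perturbation argument in which the initial datum is free.

We finally mention related counterexamples. Singularities from smooth data for parabolic systems with specially designed coefficients were constructed in \cite{StJo95} and, in the plane, in \cite{Moo17}. For reaction-diffusion systems with mass dissipation, see \cite{PiSc97}. We know of no published blow-up example for the SKT model. Choosing the initial datum so as to suppress finitely many unstable modes, as in the last step of the proof, is a classical device \cite{BrKu94,MeZa97}.

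\section{Proof of Theorem \ref{thm}}

It suffices to construct the matrix and the profile for $n=6$, since a species can be split into equal parts with identical coefficients. Let $0<k\le1/10$ and $\nu=2-k$. We write $r=|y|=e^{-s}$, a dot denotes $d/ds$, and $z^\pm=\max\{\pm z,0\}$. The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

\subsection{The profile equations}

Let $a$ be a symmetric matrix with $a_{il}\ge0$ and $a_{ii}>0$. Set $F_i(U)=U_i\sum_la_{il}U_l$ and $A=F'$. For positive $U$, the matrix $\diag(1/U_i)A(U)$ is symmetric positive definite, with quadratic form $\frac12\sum_{i,l}a_{il}U_iU_l(z_i/U_i+z_l/U_l)^2$. So $A(U)$ has positive eigenvalues. For positive $V$, the equation $F(U)=V$ states that $\phi=\log U$ minimizes the strictly convex and coercive function $\frac12\sum_{i,l}a_{il}e^{\phi_i+\phi_l}-V\cdot\phi$. The same argument applies on each face of $[0,\infty)^n$. Hence $F$ is a homeomorphism of $[0,\infty)^n$ and a diffeomorphism of each open face.

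We study the system
\begin{equation}\label{2.ode}
  \dot M=-e^{-2s}U,\quad \dot V=\nu M-e^{-2s}U,
\end{equation}
with $U=F^{-1}(V^+)$ unless another relation is specified, and call $M$ the \emph{mass}. It implies
\begin{equation}\label{2.sec}
  \ddot V=e^{-2s}(kU-\dot U),
\end{equation}
which is \eqref{1.prof} as long as $V$ is positive. Solutions that start with positive $V$ have three elementary properties.
\begin{itemize}
\item[(P1)] If $V_i$ reaches zero, then $M_i\le0$ at that point, and $V_i\le0$, $U_i=0$ afterwards. Thus solutions are unique forward in $s$ and depend continuously on $a$ and on their data.
\item[(P2)] We have $\dot M_i\le0$, $\dot V_i\le\nu M_i$, and $U_i\le(V_i^+/a_{ii})^{1/2}$. Thus solutions exist for all larger $s$, and $0\le M_i(s)-M_i(\infty)\le C\sqrt{s}\,e^{-2s}$ for large $s$.
\item[(P3)] We have $\frac{d}{ds}(V_i-M_i)=\nu M_i$. Thus, if $M_i(\infty)=0$ and $V_i>M_i$ at some point, then $V_i$ is positive everywhere and has a finite positive limit.
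\end{itemize}

Near $s=-\infty$, we use the variables
$$
  f=e^{-ks}U,\quad v=e^{-2ks}V,\quad g=\nu e^{\nu s}(M-V),\quad \xi=e^{(2+k)s},
$$
in which \eqref{2.ode} becomes
\begin{equation}\label{2.far}
  \dot g=-\nu^2\xi v,\quad \xi\dot v=g-f+(\nu-2k)\xi v.
\end{equation}
A solution has \emph{amplitude} $\gamma$ if $f,g\to\gamma$ as $s\to-\infty$.

\begin{lemma}\label{lem.far}
Let $\Phi$ be smooth, let $\gamma=\Phi(v_*)$, and let the eigenvalues of $\Phi'(v_*)$ be positive.
\begin{itemize}
\item[(i)] System \eqref{2.far} with $f=\Phi(v)$ has a unique solution near $-\infty$ with $(g,v)\to(\gamma,v_*)$. It depends continuously on $(\Phi,v_*)$, and $|v-v_*|+|\dot v|=O(\xi)$.
\item[(ii)] Let this solution exist on $(-\infty,S]$. Consider a solution to \eqref{2.far} on $(-\infty,s']$, $s'\le S$, with $|f-\Phi(v)|\le\eps$, $g(-\infty)=\gamma$, and $|v(-\infty)-v_*|\le\eps$. If $\eps$ is small, the two solutions differ by at most $C\eps$.
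\end{itemize}
\end{lemma}

\begin{proof}
Let $\tau=-1/((2+k)\xi)$, so that $d\tau=ds/\xi$. With $B=\Phi'(v_*)$, bounded solutions are characterized by $g=\gamma-\nu^2\int_{-\infty}^s\xi v\,ds'$ and
$$
  v-v_*=\int_{-\infty}^\tau e^{-(\tau-\tau')B}\big(g-f+B(v-v_*)+(\nu-2k)\xi v\big)d\tau'.
$$
For $f=\Phi(v)$, this is a contraction in a small ball of the supremum norm on a half-line where $\xi$ is small. This gives existence, uniqueness, continuity, and $v-v_*=O(\xi)$. The same formula proves (ii) on that half-line, and Gronwall's lemma covers the remaining interval. Finally, $z=dv/d\tau$ is bounded and solves $dz/d\tau=-(B+O(\xi))z+O(\xi^2)$. Hence $z=O(\xi^2)$ and $\dot v=O(\xi)$.
\end{proof}

Taking $\Phi=F^{-1}$, every positive amplitude determines a solution to \eqref{2.ode} on $\R$, and $M(\infty)$ is continuous in the amplitude and in $a$. Our goal is $M(\infty)=0$.

\subsection{Study of some auxiliary problems}

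The first lemma describes a species and its partner after a transition. It allows us to prescribe small residual masses.

\begin{lemma}[Two-species core]\label{lem.core}
For every sufficiently small $k$, there exist $\beta_0>0$, a symmetric $2\times2$ matrix $\alpha$ with positive entries, and numbers $M^*$, $V^*$, where $(\alpha,M^*,V^*)$ depends continuously on $\beta\in\R^2$, $|\beta|\le\beta_0$, such that
\begin{equation}\label{2.target}
  0<\nu M^*<(V^*/\alpha_{22})^{1/2}<1/2,\quad V^*<1/4,
\end{equation}
and the following holds. Let $(M,V,U)$ solve \eqref{2.ode} on $[0,\infty)$ with $M(0)=(1,M^*)$ and $V(0)=(0,V^*)$. Assume that $0\le U_i\le(V_i^+/\alpha_{ii})^{1/2}$, and that $V_i=U_i\sum_l\alpha_{il}U_l$ wherever $V_1,V_2>0$. Then $|M(\infty)-\beta|\le\beta_0/4$, and $V_2>M_2$ at some point.
\end{lemma}

\begin{proof}
\emph{Step 1: leaving the origin.} For small $\eps>0$, take $\alpha_{11}=1$, $\alpha_{12}=1/2$, $\alpha_{22}=1/(4\eps)$. In Steps 1 and 2, we divide the second components of $M,V,U$ by $\eps$ and write $U=(X,W)$. Then
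$$
  V_1=X^2+\frac\eps2XW,\quad V_2=\frac14W^2+\frac12XW,\quad
  A(1,1)=\begin{pmatrix}2+\eps/2&\eps/2\\1/2&1\end{pmatrix}.
$$
Consider the solution that is regular at $r=0$ with $U(0)=e:=(1,1)$. With $\rho=r^2/2$, $M=\int_0^\rho U$, and $z=r\,dV/dr$, it satisfies
$$
  \frac{dV}{d\rho}=U-\frac{\nu M}{2\rho}=\frac{z}{2\rho},\quad
  \frac{dz}{d\rho}=A(U)^{-1}z+kU,\quad z(0)=0.
$$
As $k\to0$, we have $U=e+O(k)$ and $z/k\to\int_0^\rho\exp(\rho'A(e)^{-1})e\,d\rho'$ on bounded intervals. The projection of $e$ onto the eigenspace of the smaller eigenvalue of $A(e)$ tends to $(0,1/2)$ as $\eps\to0$. Its components have opposite signs, since $A(e)$ has positive entries. Thus $-z_1/k$ and $z_2/k$ are as large as we wish at some fixed $\rho_1$, provided that $k$ is small.

The matrix $A(U)^{-1}$ has positive diagonal and negative off-diagonal entries. Hence, beyond $\rho_1$, the functions $-z_1$ and $z_2$ stay positive and grow at least exponentially, $X$ decreases, and $W$ increases, until $|U-e|=1/2$ at some $\rho_k$. Clearly $\rho_k\to\infty$ as $k\to0$. Integrating $dV/d\rho$ over $(\rho_k-1,\rho_k)$ gives $|z(\rho_k-1)|\le C\rho_k$, and so $|z|\le C\rho_ke^{-c(\rho_k-\rho)}$ on $[\rho_1,\rho_k-1]$. Therefore, $U\to e$ uniformly on $[0,\rho_k-\sqrt{\rho_k}]$, and $M(\rho_k)/\rho_k\to e$.

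\emph{Step 2: the first species vanishes.} Along a subsequence of any sequence $k\to0$, the functions $V(\rho_k+\cdot)$ converge to a solution of $V'=U-e$. It starts with $X\le1\le W<2$, $U\ne e$, and $\zeta:=1+\eps/2-V_1\ge0$. Since $(U-e)'=A^{-1}(U-e)$, the function $X$ decreases and $W$ increases strictly. Moreover, $V_2'\le W\le2\sqrt{V_2}$. Thus $V_1$ reaches zero in finite time, with derivative $-1$.

Once $W\ge2$, we have
$$
  \zeta+\eps/2\le1-X^2+\eps(1-X)\le3(1-X)=3\zeta'.
$$
So $V_1$ vanishes after a further time of at most $3\log(4/\eps)$. At its zero, $1<W\le3+6\log(4/\eps)$. We fix $\eps$ so small that $\eps W\le1/8$.

The zero is transversal. Consequently, for all small $k$, the function $V_1$ has a first zero at a large radius $R$, where $2M/R^2$ is close to $e$. We restore the factor $\eps$ and apply the scaling
\begin{equation}\label{2.scale}
  (r,M,V,U,\alpha)\mapsto(r/R,\ M/m,\ V/m,\ R^2U/m,\ m\alpha/R^4),
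\end{equation}
where $m$ is the value of $M_1$ at the zero. Now the zero is at $s=0$, with $M_1=1$. There, $M_2$ is close to $\eps$, $U_2$ is close to $2\eps W\in(2\eps,1/4]$, and $V_2$ is close to zero. This gives \eqref{2.target} for $\beta=0$.

\emph{Step 3: residual masses.} Fix $k$ and call this solution $(M^0,V^0)$. It satisfies $M^0(\infty)=0$ and $V^0(\infty)>0$. For large $S$, solve \eqref{2.ode} with the data $(M^0(S)+\beta,V^0(S))$ at $s=S$. For small $\beta$ and $0\le s-S\le|\beta|^{-1/2}$, a continuity argument gives
$$
  |V-V^0|\le4|\beta|(s-S),\quad |M-M^0-\beta|\le Ce^{-2S}|\beta|.
$$
Afterwards, the upper bound for $U_i$ shows, as in (P2), that $M$ changes by $o(|\beta|)$. Thus $|M(\infty)-\beta|\le|\beta|/8$ if $S$ is large and $\beta_0$ is small. Also $V_2(S)>M_2(S)$. Backwards from $S$, the solution reaches $V_1=0$ transversally near $s=0$. Applying \eqref{2.scale} again, with $R$ and $m$ close to one, defines $\alpha$, $M^*$, and $V^*$.
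\end{proof}

From now on, $k$ and $\beta_0$ are fixed. The next lemma describes a partner before its transition. The influence of the other species enters only through a bound.

\begin{lemma}\label{lem.one}
Consider scalar solutions to \eqref{2.ode} with amplitude $\gamma>0$, $U\ge0$, and $V^+=U(\alpha U+Q)$. Here $Q(s)\ge0$ is continuous and $\alpha$ lies in a compact subset of $(0,\infty)$. Let $s'\le0$.
\begin{itemize}
\item[(i)] If $Q\le Ke^{\omega s}$ for $s\le s'$, where $|\omega|\le k$ and $4(2\alpha\gamma+K)e^{(2+\omega)s'}\le1$, then $V\le2\gamma(2\alpha\gamma+K)e^{(k+\omega)s}$ for $s\le s'$.
\item[(ii)] If $Q\le Ke^{-ks/2}$ for $s\le s'$, then $V\le C\gamma e^{ks/2}$ for $s\le s'$, where $C$ is bounded for bounded $K$ and $\gamma$.
\item[(iii)] If $Q=0$, then $\dot V>0$ on $\R$ and $M(\infty)>0$.
\item[(iv)] Let $Q\le Ke^{-ks/2}$ for $s\le0$. For fixed $K$, we have $V(0)\to\infty$ as $\gamma\to\infty$, uniformly in $Q$. If $\gamma$ lies in a compact subset of $(0,\infty)$ and $K$ is small, then $\nu M(0)>(V(0)^+/\alpha)^{1/2}$.
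\end{itemize}
\end{lemma}

\begin{proof}
While $V>0$, we have $g\le\gamma$ and hence
$$
  \dot V\le\nu V+\gamma e^{-\nu s}-e^{-2s}U.
$$
The bound in (i) holds strictly near $-\infty$. At a first point of equality, $U\ge2\gamma e^{ks}$, and so $\dot V<0$. This is impossible, since the bound is nondecreasing. Statement (ii) follows from (i) and, on the remaining bounded interval, from Gronwall's lemma.

Let $Q=0$. By \eqref{2.sec}, $z=\dot V$ solves $\dot z=e^{-2s}(kU-z/(2\alpha U))$ while $V>0$. If $z\le0$ at such a point, then $z<0$ at all earlier points, which contradicts $V(-\infty)=0$. So $U$ increases, $e^{-2s}/U$ is integrable at $+\infty$, and $\nu M(\infty)=z(\infty)>0$. This proves (iii). We only used that $V>0$ near $-\infty$ and $V(-\infty)=0$.

Next, take a sequence with $K\to0$ and with $\alpha$, $\gamma$ converging to positive limits. By (ii) and \eqref{2.far}, there is a fixed half-line on which $g=\gamma+O(e^{\nu s})$, $M>0$, and hence $0<V\le Ce^{ks/2}$. A subsequence converges locally uniformly to a solution with $Q=0$, to which the proof of (iii) applies. The inequality $\dot V(0)>0$ for the limit gives the second claim in (iv).

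For the first claim, write $\gamma=e^{(2+k)S}$, use the variable $s+S$, and divide $U,Q$ by $e^{2S}$ and $M,V$ by $e^{4S}$. The new amplitude is one, and the new $K$ tends to zero as $S\to\infty$. Every limit has $M(\infty)>0$. By the estimate in (P2), the rescaled $V$ stays bounded from below up to the point $S$. Thus $V(0)\ge ce^{4S}$.
\end{proof}

The last auxiliary problem produces the slopes of the second and third species.

\begin{lemma}\label{lem.pair}
For small $\theta>0$, system \eqref{2.ode} with $V_2=U_2(e^{ks}+U_3)$, $V_3=U_2U_3$ and amplitude $(1,\theta)$ has a positive solution $(M_i^0,V_i^0)_{i=2,3}$ on $\R$. It satisfies $m_i:=M_i^0(\infty)>0$ and $\kappa^0:=V_3^0/(V_2^0-V_3^0)\asymp1$. Moreover, $m_3/m_2\to0$ as $\theta\to0$.
\end{lemma}

\begin{proof}
Divide $M_3,V_3,U_3$ by $\theta$. Then $f_2=v_2-\theta v_3$ and $f_3=v_3/(v_2-\theta v_3)$, and Lemma \ref{lem.far} applies for small $\theta\ge0$. For $\theta=0$, the derivatives $z_i=\dot V_i$ are positive near $-\infty$ and solve
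$$
  \dot z_2=e^{-(2+k)s}(2kV_2-z_2),\quad
  \dot z_3=\frac{e^{-\nu s}}{V_2}\Big(\frac{V_3z_2}{V_2}-z_3\Big).
$$
So they stay positive and have positive limits $\nu M_i(\infty)$. For small $\theta$, the solution is close to this one up to a large $S$. Beyond $S$, as long as $V_2\asymp V_3\asymp s$, we have $U_i\le Cse^{ks}$, and the masses change by at most $CSe^{-\nu S}$. Hence these bounds persist, and the limits of the rescaled masses are continuous at $\theta=0$.
\end{proof}

\subsection{Choice of the coefficients}

Fix $\theta$ so small that $m_3\le\beta_0(m_2-m_3)/4$. For $\Lambda>0$, let $Y^0$ be given by the scalar solution to \eqref{2.ode} with
\begin{equation}\label{2.pme}
  U=\Lambda Y^0,\quad V=2\kappa^0(\infty)(Y^0)^2,\quad\mbox{and amplitude }\Lambda.
\end{equation}
By Lemma \ref{lem.one}(iii), its final mass $m_0$ is positive, $Y^0\asymp e^{ks}$ for $s\le0$, and $Y^0\asymp\sqrt{1+s}$ for $s\ge0$. By scaling, $m_0$ is proportional to $\Lambda^{2k/(2+k)}$. Set
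$$
  m_1=m_0+m_2-m_3,\quad \mu_1=m_1-m_2-m_3,\quad \mu_2=m_2-m_3,\quad \mu_3=m_3.
$$
We fix $\Lambda$ so large that $m_2+m_3<\mu_1\min\{\beta_0/4,k/8\}$.

Define the piecewise affine functions
$$
  \bar V_1=m_2-m_3+m_1(\min\{\ell,\ell_1\}-1),\quad
  \bar V_2=m_2\min\{\ell,\ell_2\},\quad \bar V_3=m_3\min\{\ell,\ell_3\}
$$
of $\ell\ge1$, where
$$
  \ell_1=1+\frac{2m_3}{\mu_1},\quad \ell_2=\ell_1\Big(1+\frac{2m_3}{\mu_2}\Big),\quad
  \ell_3=\frac{(m_2+m_3)\ell_1+m_2\ell_2}{m_3}.
$$
At $\ell=\ell_j$, the function $\bar V_j$ equals the sum of the other two. It is smaller than this sum for all other $\ell>1$ if $j=1,2$, and for $1\le\ell<\ell_3$ if $j=3$. Since $\ell_1-1<\frac k8(\ell_2-\ell_1)$, we can fix $\eta_0>0$, smaller than a quarter of the mutual distances of $1,\ell_1,\ell_2,\ell_3$, such that
\begin{equation}\label{2.eta}
  2(\ell_1-1+\eta_0)<\tfrac k2(\ell_2-\ell_1-3\eta_0).
\end{equation}

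Let $L$ be large. Species $j+3$ is the partner of species $j$. For each $j=1,2,3$, we have the parameters
\begin{equation}\label{2.par}
  |s_j/L-\ell_j|\le\eta_0,\quad \gamma_j\in[\underline\gamma_j,\overline\gamma_j],\quad
  D_j\in[\underline D_j,\overline D_j],\quad |\beta_j|\le\beta_0.
\end{equation}
The positive end points are chosen in Lemma \ref{lem.sign}, independently of $L$. Introduce the rescaled densities $Y_j$, $X_j$, $W_j$ by
\begin{gather*}
  U_1=\Lambda e^{2L}Y_1,\quad U_2=e^{-kL}Y_2,\quad U_3=e^{kL}Y_3,\\
  U_j=\mu_je^{2s_j}X_j,\quad U_{j+3}=\mu_je^{2s_j}W_j.
\end{gather*}
Observe that $X_j\le e^{-\eta_0L}Y_j$. We define the symmetric matrix $a$ through the partial pressures $E_{il}=a_{il}U_iU_l$. With $\alpha^j=\alpha(\beta_j)$, $\pi(1)=3$, and $\pi(2)=\pi(3)=1$, let
\begin{gather*}
  E_{12}=Y_1Y_2,\quad E_{13}=Y_1Y_3,\quad E_{23}=Y_2Y_3,\quad
  E_{\pi(j),j+3}=\mu_jD_jY_{\pi(j)}W_j,\\
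  E_{jj}=\mu_j\alpha_{11}^jX_j^2,\quad E_{j,j+3}=\mu_j\alpha^j_{12}X_jW_j,\quad
  E_{j+3,j+3}=\mu_j\alpha^j_{22}W_j^2.
\end{gather*}
The remaining entries are zero for the moment. We consider the solution to \eqref{2.ode} whose amplitude is given by
$$
  Y_1\sim e^{k(s-L)},\quad U_2\sim e^{ks},\quad U_3\sim\theta e^{ks},\quad
  W_j\sim\gamma_je^{k(s-s_j)}\quad\mbox{as }s\to-\infty.
$$
In the variable $s-s_j$, the triple $(M_{j+3}/\mu_j,V_{j+3}/\mu_j,W_j)$ is a solution as in Lemma \ref{lem.one}, with
$$
  \alpha=\alpha^j_{22},\quad \gamma=\gamma_j,\quad Q=Q_j:=D_jY_{\pi(j)}+\alpha^j_{12}X_j.
$$
Below, $o(1)$ refers to $L\to\infty$, uniformly in $s$ and in the parameters \eqref{2.par}, and $f\simeq g$ means $f=(1+o(1))g$.

\subsection{The outer region}

\begin{lemma}\label{lem.out}
At $t_0=L+\sqrt L$, we have $M_i=m_i+o(1)$ and $V_i\simeq\nu L\bar V_i(1)$ for $i=1,2,3$, as well as $V_1-V_2+V_3\simeq\nu m_0\sqrt L$. For $s\le t_0$, we have $Y_1,Y_3\le L$ and $X_j=o(1)$.
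\end{lemma}

\begin{proof}
Set $Y_1^0=Y^0(s-L)$, $Y_2^0=(V_2^0-V_3^0)/Y_1^0$, and $Y_3^0=\kappa^0Y_1^0$. The five ratios $Y_i/Y_i^0$ ($i=1,2,3$) and $M_i/M_i^0$ ($i=2,3$) tend to one at $-\infty$. We work on the largest half-line in $(-\infty,t_0]$ on which they lie in $[1/2,2]$, and show that they equal $1+o(1)$ there. The half-line then reaches $t_0$.

\emph{Step 1: reduction to three species.} We have $Y_3\asymp Y_1\le Ce^{k(s-L)}$ and $Y_2\le Ce^{2kL}Y_1$. Hence $X_j/Y_1$ is exponentially small in $L$, and $Q_j\le Ce^{k(s-L)}$. Lemma \ref{lem.one}(i) with $\omega=k$ and $K=Ce^{k(s_j-L)}$ gives
$$
  V_{j+3}\le Ce^{-k(s_j-L)}e^{2k(s-L)}=o(Y_1^2).
$$
So all partial pressures except $E_{12}$, $E_{13}$, $E_{23}$ are $o(E_{13})$. Furthermore, $E_{12}\asymp E_{23}$ and $E_{13}/E_{23}\asymp(Y_1^0)^2/V_2^0=o(1)$. With $\varphi=e^{-k(s-L)}Y_1$ and $\kappa=V_3/(V_2-V_3)\asymp1$, it follows that
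\begin{gather}
  U_2\simeq\frac{V_2-V_3}{\varphi e^{ks}},\quad U_3\simeq\kappa\varphi e^{ks},\label{2.rel1}\\
  \widetilde V:=V_1-V_2+V_3\simeq2\kappa Y_1^2,\quad
  \widetilde U:=e^{-2L}(U_1-U_2+U_3)\simeq\Lambda Y_1.\label{2.rel2}
\end{gather}

\emph{Step 2: estimate of $\varphi$.} Together with $\widetilde M=M_1-M_2+M_3$, the functions $\widetilde V$, $\widetilde U$ solve \eqref{2.ode} in the variable $\sigma=s-L$. We use \eqref{2.far} for this solution, with $\xi=e^{(2+k)\sigma}$ and $\sigma\le0$. The first equation gives $\widetilde g=\Lambda+o(1)+O(\xi)$. The equations for $V_2,V_3$ give $|\dot\kappa|\le C(1+e^{-(2+k)s})$, so that $\xi|\dot\kappa|\le C\xi+o(1)$. Therefore, $\zeta=\widetilde v/(2\kappa)\simeq\varphi^2$ satisfies
$$
  2\kappa\xi\dot\zeta=\Lambda(1-\sqrt\zeta)+o(1)+O(\xi),\quad \zeta(-\infty)=1+o(1).
$$
Comparison with the barriers $1\pm(o(1)+C\xi)$ yields
\begin{equation}\label{2.phi}
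  |\varphi-1|\le o(1)+Ce^{(2+k)(s-L)}\quad\mbox{for }s\le L.
\end{equation}

\emph{Step 3: convergence.} By \eqref{2.rel1}, \eqref{2.phi}, and Lemma \ref{lem.far}(ii), we have $M_i\simeq M_i^0$ and $V_i\simeq V_i^0$ for $i=2,3$ and $s\le S$, for every fixed $S$. Since $e^{-2s}U_i\le Ce^{-s}$ for $s\ge0$, this extends to the whole half-line. In particular, $\kappa\simeq\kappa^0(\infty)$ for $s\ge L/2$.

By \eqref{2.rel2}, \eqref{2.phi}, and the uniqueness in Lemma \ref{lem.far}, $(\widetilde M,\widetilde V)$ converges to the solution \eqref{2.pme}, locally uniformly in $\sigma$. As $e^{-2\sigma}\widetilde U\le Ce^{-\sigma}$ for $\sigma\ge0$, the ratios converge uniformly for all $\sigma\ge0$ as well. Hence $Y_i\simeq Y_i^0$. Evaluating at $t_0$, where $\widetilde M=m_0+o(1)$, finishes the proof.
\end{proof}

\subsection{The three transitions}

Let $N_1=\{2,3\}$, $N_2=\{1,3\}$, and $N_3=\{1,2,4\}$. These are the species that are expelled when $Y_j$ is large. Define
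$$
  G_j=V_j-\sum_{l\in N_j}V_l^+,\quad H_j=M_j-\sum_{l\in N_j}M_l,\quad
  B_j=\sum_{l\in N_j}\sum_{i\ne j}E_{li}.
$$
The following lemma is purely algebraic.

\begin{lemma}\label{lem.alg}
Assume that $V_1,V_2,V_3>0$ and $V_i\le L^2$ for all $i$.
\begin{itemize}
\item[(i)] If $G_j\le-1/L$, then $Y_j\le L^5$. If also $s\ge t_0$, then $e^{-2s}U_j\le e^{-\sqrt L}$.
\item[(ii)] For $j=1$, assume additionally that $V_5,V_6\le L^{-2}$. Then
$$
  \mu_jX_j(\alpha^j_{11}X_j+\alpha^j_{12}W_j)=G_j^++O(L^{-2}),\quad B_j=G_j^-+O(L^{-2}),
$$
and $G_j\ge1/L$ implies $Y_{\pi(j)}\le L^{-3}$.
\end{itemize}
\end{lemma}

\begin{proof}
All $X_l$ and $W_l$ are bounded by $CL$. If $Y_j>L^5$, then $Y_l\le L^{-3}$ for $l\ne j$ and, in the case $j=3$, also $W_1\le CL^{-3}$. Hence $B_j=O(L^{-2})$. Since $G_j\ge-B_j$, this proves the first claim in (i). The second one follows from $e^{-2s}U_j\le Ce^{-2(s-L)}Y_j$.

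In (ii), we have $G_j=E_{jj}+E_{j,j+3}-B_j+O(L^{-2})$. Either $Y_j>L^5$ and $B_j=O(L^{-2})$, or $Y_j\le L^5$ and $E_{jj}+E_{j,j+3}$ is exponentially small. This gives all assertions.
\end{proof}

With $t_j=(\ell_j-2\eta_0)L$, we associate to $s_j$, $\gamma_j$, $D_j$, $\beta_j$, in this order, the residuals
\begin{align*}
  R_{j1}&=\big(G_j(t_j)+\nu H_j(t_j)(s_j-t_j)\big)/L, &
  R_{j2}&=V_{j+3}(s_j)/\mu_j-V^*(\beta_j),\\
  R_{j3}&=M^*(\beta_j)-M_{j+3}(s_j)/\mu_j, &
  R_{j4}&=(M_j(\infty),M_{j+3}(\infty))/\mu_j.
\end{align*}
They are continuous functions of the parameters \eqref{2.par}.

\begin{lemma}[Key lemma]\label{lem.key}
Let $j\in\{1,2,3\}$, and let all residuals $R_{li}$ with $l<j$ vanish. Set $\sigma=s-s_j$.
\begin{itemize}
\item[(i)] We have $R_{j1}=\nu\mu_j(s_j/L-\ell_j)+o(1)$.
\item[(ii)] Let $R_{j1}=0$. On $[t_0,s_j+\sqrt L]$, all $V_i$ are at most $CL$, $V_i\simeq\nu L\bar V_i(s/L)$ for $i\le3$, and $M_l=m_l+o(1)$ for $j<l\le3$. Moreover,
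\begin{align}
  &H_j=\mu_j+o(1),\quad G_j=(\nu\mu_j+o(1))\sigma+o(1) &&\mbox{for }-\sqrt L\le\sigma\le0,\label{2.gap}\\
  &X_j=o(1),\quad Y_{\pi(j)}\le C_0e^{-k\sigma/2} &&\mbox{for all }\sigma\le0,\label{2.input}
\end{align}
where $C_0$ does not depend on the end points in \eqref{2.par}.
\item[(iii)] If also $R_{j2}=R_{j3}=0$, then $|R_{j4}-\beta_j|\le\beta_0/2+o(1)$.
\item[(iv)] If also $R_{j4}=0$, then $V_j$ and $V_{j+3}$ are positive on $\R$ with positive limits at $+\infty$, and $V_{j+3}\le C$. For $\sigma\ge\sqrt L$ and $i\in\{j,j+3\}$, both $M_i$ and $e^{-2s}U_i$ lie in $[0,e^{-\sqrt L}]$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: partners far from their transition.} By Lemma \ref{lem.out} and (P2), $V_1\le CL$ on $[t_0,2\ell_3L]$. So $X_1\le C\sqrt L$ and $Y_1\le Le^{2(s_1-L)}$ there. In view of \eqref{2.eta},
\begin{equation}\label{2.crude}
  Y_1\le e^{k(s_2-s)/2}\quad\mbox{for }s\le(\ell_1+2\eta_0)L.
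\end{equation}
Outside the first transition, we will have $Y_{\pi(l)}\le L^5$, which is at most $e^{k(s_l-s)/2}$ for $s\le s_l-\sqrt L$. As long as one of these two bounds applies and $X_l=o(1)$, Lemma \ref{lem.one}(ii) gives
\begin{equation}\label{2.partner}
  V_{l+3}\le Ce^{k(s-s_l)/2}.
\end{equation}

\emph{Step 2: between two transitions.} We use induction on $j$ and start at $s_{j-1}+\sqrt L$, where $s_0=L$. We continue up to at most $s_j-\sqrt L$, as long as
$$
  V_i\le L^2\ \ (i\le6),\quad |V_i/(\nu L)-\bar V_i(s/L)|\le c\ \ (i\le3),\quad
  G_l\le-1/L\ \ (l\ge j),
$$
where $c>0$ is small and fixed. By Lemma \ref{lem.alg}(i) for $l\ge j$ and by (iv) for $l<j$, we have $e^{-2s}U_l\le e^{-\sqrt L}$ for $l=1,2,3$. So these masses are constant and these pressures are affine, up to errors $O(L^2e^{-\sqrt L})$. For $j\ge2$, the same holds for species 4. Hence $V_i\simeq\nu L\bar V_i(s/L)$ for $i\le3$.

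For $l>j$, the strict inequalities for $\bar V_l$ imply that $G_l\le-1$. The only exception is $G_2$ near $t_0$; there, $G_2(t_0)\simeq-\nu m_0\sqrt L$ and $\dot G_2=-\nu m_0+o(1)$ give the same bound. For $j\ge2$, we also have $G_1\le-1$ if $s\ge(\ell_1+2\eta_0)L$. Thus \eqref{2.partner} holds for all $l\ge j$, while $V_{l+3}\le C$ for $l<j$.

So the only condition that can fail is $G_j\le-1/L$, and it cannot fail before $\ell_jL-o(L)$. This proves (i). If $R_{j1}=0$, then, for $s\ge t_j$,
\begin{equation}\label{2.aff}
  G_j=\nu H_j(t_j)\sigma+O(L^2e^{-\sqrt L}),\quad H_j=\mu_j+o(1),
\end{equation}
and we reach $\sigma=-\sqrt L$.

\emph{Step 3: the range $|\sigma|\le\sqrt L$.} We keep the conditions of Step 2, except the one on $G_j$. The estimates for $l\ne j$ are unchanged. In particular, Lemma \ref{lem.alg}(ii) applies, by \eqref{2.crude}--\eqref{2.partner} if $j=1$. Formula \eqref{2.aff} holds as long as $G_j\le-1/L$, hence up to $\sigma=-L^{-1/2}$, and $X_j$ is exponentially small until then. Afterwards $\dot G_j\le C$, so that
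$$
  X_j^2\le C(\sigma+L^{-1/2})+O(L^{-2}).
$$
This gives \eqref{2.gap} and $X_j=o(1)$ for $\sigma\le0$. It also shows that $M_j$ is bounded, so $V_j$ changes by $O(\sqrt L)$.

Let $\{j,l,l'\}=\{1,2,3\}$. For $\sigma\le0$, we have $2Y_lY_{l'}\le B_j\le2\mu_j|\sigma|+1=o(L)$. Thus $Y_jY_l\simeq V_l$ and $Y_jY_{l'}\simeq V_{l'}$, so that $Y_l/Y_{l'}\simeq\bar V_l(\ell_j)/\bar V_{l'}(\ell_j)$. Hence $Y_{\pi(j)}^2\le C(1+|\sigma|)$ with $C$ independent of the end points, which completes \eqref{2.input}. By Lemma \ref{lem.one}(ii) and $g\le\gamma_j$, both $V_{j+3}$ and $M_{j+3}$ are bounded from above at $\sigma=0$. So $V_{j+3}\le C(1+\sigma^+)$. All conditions persist, and (ii) is proved.

\emph{Step 4: after the transition.} Let $R_{j2}=R_{j3}=0$, and consider any sequence $L\to\infty$ with $\beta_j\to\beta$. For $0\le\sigma\le\sqrt L$, the functions
$$
  (H_j,M_{j+3})/\mu_j,\quad (G_j,V_{j+3})/\mu_j,\quad (X_j,W_j)
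$$
solve \eqref{2.ode} up to errors $O(e^{-\sqrt L})$, and $X_j,W_j\le C\sqrt{1+\sigma}$. Along a subsequence, the masses and pressures converge locally uniformly and the densities converge weakly. By \eqref{2.gap} and Lemma \ref{lem.alg}(ii), the limit satisfies the assumptions of Lemma \ref{lem.core}.

The bound on the densities controls the change of the masses for large $\sigma\le\sqrt L$, uniformly in $L$. For $\sigma\ge\sqrt L$, we have $X_j,W_j\le C\sqrt s$. So $e^{-2s}U_i$ and its integral over this range are at most $e^{-\sqrt L}$ for $i=j,j+3$. Since $M_j=H_j+\sum_{j<l\le3}m_l+o(1)$ at $\sigma=\sqrt L$, we obtain
$$
  \limsup|R_{j4}-\beta|\le\frac{\beta_0}{4}+\frac{1}{\mu_j}\sum_{j<l\le3}m_l\le\frac{\beta_0}{2}.
$$
This proves (iii). For large $L$, we have $V_j>M_j$ at $\sigma=0$ and, by Lemma \ref{lem.core}, $V_{j+3}>M_{j+3}$ at some point. If $R_{j4}=0$, then $0\le M_{j+3}\le Ce^{-\sigma}$ for $\sigma\ge0$, and (iv) follows from (P3).
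\end{proof}

\subsection{Existence of the profile}

We order the twelve residuals $R_{ji}$ lexicographically. Each belongs to a parameter that ranges over an interval or a disc.

\begin{lemma}\label{lem.sign}
The end points in \eqref{2.par} can be chosen such that, for large $L$, the following holds. If a parameter lies on the boundary of its range and all preceding residuals vanish, then its own residual points strictly outwards.
\end{lemma}

\begin{proof}
For $s_j$ and $\beta_j$, this follows from Lemma \ref{lem.key}(i), (iii). For $j=1,2,3$ in turn, we choose $\overline D_j$, then $\underline\gamma_j$ and $\overline\gamma_j$, and then $\underline D_j$.

\emph{Step 1: choice of $\overline D_j$.} Suppose that $D_j=\overline D_j$, $R_{j2}=0$, and $R_{j3}\le0$. We write $(M,V,W)$ for $(M_{j+3}/\mu_j,V_{j+3}/\mu_j,W_j)$ as functions of $t=s_j-s\ge0$. Then
$$
  V(0)=V^*,\quad M\ge M^*,\quad V'=e^{2t}W-\nu M,
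$$
and $V>0$ by (P1). Let $t_*=1+1/\min_\beta M^*$ and $\eta=e^{-2t_*}\min_\beta M^*/10$.

On $[0,t_*]$, we have $B_j=\mu_j\nu t+o(1)$. Put $z=Y_{\pi(j)}$. By the proof of Lemma \ref{lem.key}, both $Y_l$ with $l\ne j$ are bounded and comparable to $z$, and the corresponding $X_l$ are exponentially small. The earlier partners are bounded, and the later ones have pressure $o(1)$. For $j=3$, we also have $W_1\le C/Y_3\le Cz/L$. Hence
$$
  |D_jzW-\nu t|\le C_1z+o(1),
$$
where $C_1$ depends on $\overline D_l$ and $\overline\gamma_l$ only for $l<j$. Fix $z_0>0$ with $2C_1z_0\le\eta^2\min_\beta\alpha_{22}$. If $z\le z_0$, then $\alpha_{22}W^2\le V-D_jzW\le V-\nu t+\alpha_{22}\eta^2$. If $z\ge z_0$, then $W\le(\nu t_*+1)/(\overline D_jz_0)$, which is at most $\eta$ for large $\overline D_j$. In both cases,
$$
  W\le\big((V-\nu t)^+/\alpha_{22}\big)^{1/2}+\eta.
$$

By \eqref{2.target}, as long as $V-\nu t\le V^*$ and $t\le1/4$, we have
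$$
  (V-\nu t)'\le e^{1/2}(1/2+\eta)-\nu<-1.
$$
So $V=\nu t\le1/2$ at some $t\le1/4$. From then on, $V\le\nu t$ and $V'\le e^{2t_*}\eta-\nu M^*\le-M^*$. Thus $V$ vanishes before $t_*$, a contradiction. We conclude that $R_{j3}>0$.

\emph{Step 2: the other end points.} By \eqref{2.input}, $Q_j\le(C_0D_j+o(1))e^{-k\sigma/2}$ for $\sigma\le0$. Apply Lemma \ref{lem.one}(ii), (iv) with $K=C_0\overline D_j+1$. It gives $R_{j2}<0$ for small $\gamma_j$ and $R_{j2}>0$ for large $\gamma_j$, which fixes $\underline\gamma_j$ and $\overline\gamma_j$. Finally, let $D_j=\underline D_j$ be small and $R_{j2}=0$. Lemma \ref{lem.one}(iv) and \eqref{2.target} give $\nu M_{j+3}(s_j)/\mu_j>(V^*/\alpha_{22})^{1/2}>\nu M^*$, that is, $R_{j3}<0$.
\end{proof}

\begin{lemma}[Self-similar profile]\label{lem.prof}
There exist a symmetric $6\times6$ matrix with positive entries and a smooth positive radial solution $U$ to \eqref{1.prof} such that $|y|^kU(y)$ has a positive limit at infinity and $|\na^mU|\le C\langle y\rangle^{-k-m}$ for $m\le2$, where $\langle y\rangle=(1+|y|^2)^{1/2}$.
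\end{lemma}

\begin{proof}
Fix a large $L$. We deform the residuals linearly, one at a time and beginning with the last one, into the corresponding parameter minus the center of its range. No zero appears on the boundary of the parameter set. Indeed, at a zero, the later parameters are at their centers, and Lemma \ref{lem.sign} applies to the current and the earlier ones. So the residual map has Brouwer degree one.

Now add $\eps>0$ to every entry of $a$ and keep the amplitudes. For small $\eps$, the degree is unchanged, so there is a zero, and $M(\infty)=0$ for it. As $\eps\to0$, a subsequence of these zeros converges to a zero for $\eps=0$. By Lemma \ref{lem.key}(iv), the limit satisfies $V_i>M_i$ for all $i$ at some large $s$. This remains true for some $\eps>0$, which we fix. By (P3), all $V_i$ are positive and have positive limits at $r=0$.

Since $M=\int_0^rUr'\,dr'$, we have $dV/dr=rU-\nu M/r=O(r)$. So $U$ is Lipschitz continuous, \eqref{1.prof} holds across the origin, and $U$ is smooth by elliptic regularity. At infinity, Lemma \ref{lem.far} gives $\dot f=O(r^{-2-k})$. Hence $|\na U|=O(r^{-1-k})$ and $\Delta V=-r^{-k}\dot f=O(r^{-2-2k})$. As $V$ is radial, the bound for $\na^2U$ follows.
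\end{proof}

\subsection{The linearized problem}

We shift the blow-up time to $t=0$. Let $\lambda=(-(2+k)t)^{1/(2+k)}$ and $\varrho=(|x|^2+\lambda^2)^{1/2}$. The function $\bar u=\lambda^{-k}U(x/\lambda)$ solves $\pa_t\bar u=\Delta F(\bar u)$ for $t<0$, and
\begin{equation}\label{2.ubar}
  \bar u_i\asymp\varrho^{-k},\quad |\na^m\bar u|\le C\varrho^{-k-m}\ \ (m\le2),\quad
  |\pa_t\bar u|\le C\varrho^{-2-2k}.
\end{equation}
The set $Z_R=\{t<0,\ R\le\varrho\le2R\}$ has measure $cR^{4+k}$. We define the norms
\begin{align*}
  \|g\|_{\mathcal Y}&=\sup_{R>0}R^{2+2k-\delta}\bigg(R^{-4-k}\int_{Z_R}|g|^6dxdt\bigg)^{1/6},\\
  \|\phi\|_{\mathcal X}&=\|\pa_t\phi\|_{\mathcal Y}+\|\varrho^{-k}\na^2\phi\|_{\mathcal Y}
  +\sup\varrho^{k-\delta}(|\phi|+\varrho|\na\phi|).
\end{align*}

We use the $L^p$ theory \cite{DHP07,Sol65} for systems $\pa_t\phi-B\Delta\phi+B_1\cdot\na\phi+B_0\phi=g$ with bounded coefficients, where $B$ is uniformly continuous and its spectrum lies in a compact subset of $\{\operatorname{Re}z>0\}$. The $W^{2,1}_6$ norm of $\phi$ on a cylinder is bounded by $\|g\|_{L^6}+\|\phi\|_{L^2}$ on a larger cylinder with the same final time. In a smooth bounded domain, the Neumann problem with zero initial datum has a solution with $\|\phi\|_{W^{2,1}_6}\le C\|g\|_{L^6}$. In two dimensions, the $W^{2,1}_6$ norm controls $\phi$ and $\na\phi$ in a H\"older norm.

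\begin{lemma}\label{lem.lin}
For some $\delta\in(0,k/2)$, there is a bounded linear map $\mathcal S:\mathcal Y\to\mathcal X$ such that $\phi=\mathcal Sg$ solves $\pa_t\phi-\Delta(A(\bar u)\phi)=g$ in $\R^2\times(-\infty,0)$.
\end{lemma}

\begin{proof}
With $y=x/\lambda$, $\tau=-\log\lambda$, $\psi=\lambda^k\phi$, and $h=\lambda^{2+2k}g$, the equation reads
$$
  \pa_\tau\psi=\mathcal L\psi+h,\quad \mathcal L\psi=\Delta(A(U)\psi)-y\cdot\na\psi-k\psi.
$$
Let $H(y)=\diag(\langle y\rangle^{-k}/U_i)$, interpolated to its constant limit for large $|y|$. Then $z\cdot HA(U)z\ge c\langle y\rangle^{-k}|z|^2$. We use the Hilbert norm $\|\psi\|^2=\int\psi\cdot H\psi\,\langle y\rangle^{-2}dy$. Since $\diver(y\langle y\rangle^{-2})=2\langle y\rangle^{-4}$, integration by parts gives, for $h=0$,
$$
  \frac12\frac{d}{d\tau}\|\psi\|^2+c\int\langle y\rangle^{-k-2}|\na\psi|^2dy
  \le-k\|\psi\|^2+C\int\langle y\rangle^{-4}|\psi|^2dy.
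$$
This estimate yields a strongly continuous semigroup $e^{\tau\mathcal L}$; existence follows by approximation on balls and uniqueness by a cutoff.

If initial data converge weakly to zero, the solutions converge to zero in $L^2_{\rm loc}$ by the Aubin--Lions lemma. The time integral of the last term then tends to zero. Hence the essential norm of $e^{\mathcal L}$ is at most $e^{-k}$, and its spectrum outside the disc of that radius is discrete. Choose $\delta\in(0,k/2)$ such that the circle of radius $e^{-\delta}$ contains no spectrum. Let $\Pi$ be the finite-rank spectral projection belonging to the exterior of this circle.

Summing over the sets $Z_R$ with dyadic $R\ge c\lambda$, we find that
$$
  \int_\tau^{\tau+1}\|h\|^2d\tau'\le C\|g\|_{\mathcal Y}^2\,\lambda^{2\delta}
  \sum_R(\lambda/R)^{2+3k-2\delta}\le C\|g\|_{\mathcal Y}^2e^{-2\delta\tau}.
$$
Therefore,
$$
  \psi(\tau)=\int_{-\infty}^\tau e^{(\tau-\tau')\mathcal L}(I-\Pi)h\,d\tau'
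  -\int_\tau^\infty e^{(\tau-\tau')\mathcal L}\Pi h\,d\tau'
$$
is a solution with $\|\psi(\tau)\|\le Ce^{-\delta\tau}\|g\|_{\mathcal Y}$. In the original variables,
$$
  \int_{Z_R}|\phi|^2dxdt\le C\|g\|_{\mathcal Y}^2R^2\int_0^{2R}\lambda^{1-k+2\delta}d\lambda
  \le C\|g\|_{\mathcal Y}^2R^{4+k}R^{2(\delta-k)}.
$$
We rescale $x$ by $R$ and $t$ by $R^{2+k}$. By \eqref{2.ubar}, the interior $W^{2,1}_6$ estimate applies uniformly in $R$. It gives $\|\phi\|_{\mathcal X}\le C\|g\|_{\mathcal Y}$.
\end{proof}

\subsection{Blow-up in $\Omega$}

Let $\chi\in C_c^\infty(\Omega;[0,1])$ equal one near the origin, and set $u^a_i=\chi\bar u_i+1-\chi$ and $a_0=\diag(a_{i0})$. Let $\mathcal X_T$ and $\mathcal Y_T$ be the spaces above on $\Omega\times(-2T,0)$, with the Neumann condition included in $\mathcal X_T$. We claim that
$$
  \mathcal P\phi=\pa_t\phi-\Delta\big((a_0+A(u^a))\phi\big)
$$
has a right inverse $\mathcal Y_T\to\mathcal X_T$ that is bounded uniformly for small $T$.

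Let $r_0$ be so small that $\chi=1$ for $|x|\le3r_0$. Take cutoff functions such that
\begin{itemize}
\item $\chi_0=1$ for $|x|\le r_0$ and $\chi_0=0$ for $|x|\ge2r_0$,
\item $\chi_1=1$ for $|x|\le2r_0$ and $\chi_1=0$ for $|x|\ge3r_0$,
\item $\chi_2=0$ for $|x|\le r_0/2$ and $\chi_2=1$ for $|x|\ge r_0$.
\end{itemize}
Extend $g\in\mathcal Y_T$ by zero. Let $\mathcal S'$ solve the Neumann problem for $\mathcal P$ with zero datum at $t=-1$, where $u^a$ is replaced by a regular positive function in $|x|<r_0/2$. Set
$$
  \mathcal S_0g=\chi_1\mathcal S(\chi_0g)+\chi_2\mathcal S'((1-\chi_0)g).
$$
Then $\mathcal P\mathcal S_0g-g$ consists of $-\chi_1a_0\Delta\mathcal S(\chi_0g)$ and of commutators with $\chi_1$ and $\chi_2$. The first term has norm at most $Cr_0^k\|g\|_{\mathcal Y_T}$ if $\lambda(-2T)\le r_0$. The commutators are of first order and are supported in $|x|\ge r_0/2$. So they are bounded pointwise by $C(r_0)\|g\|_{\mathcal Y_T}$, and their norm is at most $C(r_0)T^{1/6}\|g\|_{\mathcal Y_T}$. Choosing first $r_0$ and then $T$ small, a Neumann series proves the claim.

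Since $F$ is quadratic, $u=u^a+\phi$ solves \eqref{1.eq} if
$$
  \mathcal P\phi=g_0+\Delta F(\phi)+b(u^a+\phi)-b(u^a),\quad
  g_0=\Delta(a_0u^a+F(u^a))+b(u^a)-\pa_tu^a.
$$
By \eqref{2.ubar}, $|g_0|\le C\varrho^{-2-k}$. As $\delta<k$, this gives $\|g_0\|_{\mathcal Y_T}\to0$ as $T\to0$. The map $\phi\mapsto\Delta F(\phi)$ is a bounded quadratic map $\mathcal X_T\to\mathcal Y_T$, uniformly in $T$. On the unit ball of $\mathcal X_T$, differences of the reaction term are bounded pointwise by $C\varrho^{\delta-2k}\|\phi-\phi'\|_{\mathcal X_T}$, so its Lipschitz constant tends to zero with $T$. The contraction principle provides a solution with $\|\phi\|_{\mathcal X_T}\to0$ as $T\to0$.

For small $T$, it follows that $u_i\ge u_i^a/2>0$ and $|u-\bar u|\le C\varrho^{\delta-k}$. Locally in $\overline\Omega\times(-2T,0)$, the functions $u$ and $\na u$ are H\"older continuous, so $u$ is smooth there by Schauder theory \cite{Sol65}. We take $u^0=u(\cdot,-T)$ and shift the time by $T$. This proves Theorem \ref{thm}. \qed

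\begin{remark}[Extensions and scope]\label{rem.ext}\rm
Extending $u$ constantly in additional variables gives blow-up in cylinders $\Omega\times\Omega'$ of every dimension $d\ge3$. Replacing $u_i$ by $u_i/\pi_i$ gives examples for any prescribed detailed-balance weights. Let $a_{i0}>0$ and $b=0$. Then $u$ satisfies \eqref{1.ei} before $T$, and a global weak solution with the datum $u^0$ exists \cite{CDJ18}. Every solution in the weak--strong uniqueness class of \cite{ChJu19} coincides with $u$ before $T$ and is therefore unbounded. The construction gives no information on $n\le5$, on $d=1$, or on the stability of the singularity.
\qed\end{remark}

\begin{remark}[Volume filling]\rm
Consider \eqref{1.vf} with the functions $p_i$ from Theorem \ref{thm}, a smooth $q$ with $q(1)=1$, and particles of volume $\eps$, so that $u_0=1-\eps\sum_iu_i$. Let $u$ be the solution from Theorem \ref{thm} with $b=0$. As $\eps\to0$, the classical solutions with the datum $u^0$ converge to $u$ on every interval $[0,T']$ with $T'<T$, by continuous dependence on the coefficients. Hence the volume-filling bound $u_i\le1/\eps$ cannot be replaced by a bound that is uniform in the particle volume.
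\qed\end{remark}

\end{document}
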